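\documentclass[reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\GSp}{GSp}
\DeclareMathOperator{\GSO}{GSO}
\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\Sht}{Sht}
\DeclareMathOperator{\Hk}{Hk}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\ori}{or}
\DeclareMathOperator{\cre}{cr}
\newcommand{\F}{\mathbb F}
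\newcommand{\A}{\mathbb A}
\newcommand{\C}{\mathbb C}
\newcommand{\Ql}{\overline{\mathbb Q}_\ell}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\g}{\mathfrak g}
\newcommand{\w}{\mathsf w}
\newcommand{\sS}{\mathsf S}
\newcommand{\sK}{\mathsf K}
\newcommand{\wt}{\widetilde}

\title[Base change and algebraic cycles]{Quadratic base change over function fields is induced by algebraic cycles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $K$ be a global function field of odd characteristic. We prove that base change of non-dihedral cuspidal representations of $\GL_2$, along any Galois extension of $K$ of $2$-power degree, is induced by algebraic correspondences between Drinfeld's surfaces of shtukas. This verifies the Tate conjecture for the codimension two classes defined by base change, with no hypothesis on ramification. The main step works in every rank: theta functions for the pairs $(\GSp_{2n},\GSO_{2n})$ and $(\GSp_{2n},\GSO_{2n+2})$ are intersection numbers of algebraic cycles on products of moduli of shtukas, with moving legs on both factors. The cycles are built from the square root Euler class of a Maslov index.
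\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

B\"ockle, Feng, Harris, Khare and Thorne \cite{BFHKT} established cyclic base change over function fields for cuspidal representations with Zariski-dense parameter, in all large enough prime degrees. Their liftings come from an automorphy lifting theorem, which supplies no geometric link between a form and its lift in characteristic zero. Such a link is nevertheless expected. A cuspidal representation and its base change contribute the same Galois representation to the cohomology of two different moduli spaces of shtukas. The Tate conjecture predicts that an algebraic correspondence accounts for this coincidence. To our knowledge none has been constructed, even for the surfaces of shtukas of rank two.

In this paper we construct these correspondences for $\GL_2$ and extensions of $2$-power degree, together with their analogues for theta lifting in arbitrary rank.

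\subsection{Base change and algebraic cycles}

Let $X$ be a smooth, projective, geometrically connected curve over $\F_q$, with $q$ odd, and let $K=\F_q(X)$. Let $\pi$ be a cuspidal automorphic representation of $\GL_2(\A_K)$ with central character of finite order, and let $\sigma$ be its $\ell$-adic Galois representation. Shtukas of rank two and level $N$, taken modulo a central lattice acting trivially on $\pi$, form a family of surfaces over an open subset of $X\times X$. The compactly supported $H^2$ of this family has the Hecke eigenspace
\[
\cH(\pi)\cong\pi^N\otimes(\sigma\boxtimes\sigma^\vee),
\]
where $\pi^N$ is the space of vectors of level $N$ (see \S\ref{ssec: cohomology}).

Let $K'/K$ be a finite separable extension, with curve $X'$. Suppose that the restriction $\sigma'$ of $\sigma$ to $K'$ is geometrically irreducible, and let $\pi'$ be the base change of $\pi$. Let $\eta$ be the generic point of the square of $X'$ over an algebraic closure of its field of constants. Over $\eta$ we have two surfaces $\sS$ and $\sS'$, classifying shtukas on $X$ and on $X'$ of arbitrary levels $N$ and $N'$. A cycle $Z$ of codimension two on $\sS\times_\eta\sS'$ defines a Galois-invariant pairing
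\[
\langle\ ,\ \rangle_Z\colon\cH(\pi)\times\cH(\pi'^\vee)\to\Ql,\qquad
\langle u,u'\rangle_Z=\int[Z]\cup u\cup u'.
\]
By Schur's lemma, the invariant pairings are exactly the $\beta\otimes\mathrm{can}$. Here $\beta$ is a bilinear form on $\pi^N\times(\pi'^\vee)^{N'}$, and $\mathrm{can}$ is the duality between $\sigma'\boxtimes\sigma'^\vee$ and $\sigma'^\vee\boxtimes\sigma'$.

\begin{theorem}\label{thm: BC}
Suppose that $K'/K$ is a tower of quadratic extensions, for example a cyclic extension of $2$-power degree, and that $\sigma'$ is geometrically irreducible. Then for every $\beta$ there is a cycle $Z$ of codimension two on $\sS\times_\eta\sS'$, with coefficients in $\Ql$, such that $\langle\ ,\ \rangle_Z=\beta\otimes\mathrm{can}$.
\end{theorem}

The irreducibility hypothesis holds for all such $K'$ if $\pi$ is not dihedral. In that case the projective image of $\sigma'$ is Zariski dense or contains $A_4$, and the geometric image contains its commutator subgroup. There is no local hypothesis, so $\pi$ may be everywhere unramified.

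\begin{remark}
The existence of $\pi'$ is known from the Langlands correspondence; what is new is the cycle. We fall short of the natural general statement, for all reductive groups and all degrees. Our method needs a kernel coming from the Weil representation, and for base change we have one only for $\GL_2$ in degree two.
\end{remark}

\subsection{Theta functions and algebraic cycles}

Let $G_1=\GSp_{2n}$ and $G_2=\GSO_{2m}$ with $m\in\{n,n+1\}$, or let $G_1=\GL_2$ and $G_2=\Res_{K'/K}\GL_2$ with $K'/K$ quadratic. Consider $G_i$-shtukas with two legs, whose types are the minuscule coweight of a spin or half-spin representation of the dual group and its inverse. Let $\Sht$ be the open and closed part of the fibre product of these two stacks on which the similitude factors cancel. When the two legs meet at a point $x$, each pair $b$ of bundles over $\F_q$ defines a flag variety $Y_{b,x}$ in the fibre of $\Sht$, of half its dimension.

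\begin{theorem}\label{thm: intro theta}
Let $\theta$ be a theta function for $(G_1,G_2)$, of any level, and let $\Sigma$ be a finite set of pairs $b$. Then there is an algebraic cycle on the total space of $\Sht$ whose intersection number with $Y_{b,x}$ is $\theta(b)$, for all $b\in\Sigma$ and all $x$.
\end{theorem}

The precise formulation is Theorem \ref{thm: theta}. The $Y_{b,x}$ define V.~Lafforgue's creation operators, which embed cusp forms in the cohomology of shtukas. So the theorem says that the theta pairing between cusp forms extends to an algebraic pairing between cohomology groups, at every position of the legs.

The proof runs as follows. Near $\Sigma$, the function $\theta$ is a sign times the Gauss sum of a quadratic form $A$ which varies algebraically with $b$. A shtuka relates $b$ to its Frobenius twist by two modifications. After a finite \'etale cover this gives an identity
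\[
A(v)^q-A(v)=Q(\ev v),
\]
where $(\cQ,Q)$ is a nondegenerate quadratic bundle. On the locus where $\ev v$ lies in a maximal isotropic subspace of $\cQ$, the function $A(v)$ takes values in $\F_q$, and we weight the pieces of this locus by an additive character. The two families of isotropic subspaces contribute opposite amounts, so one family must be chosen globally. The main point is Proposition \ref{prop: orientation}, which shows that this is possible. Along $Y_{b,x}$ the global choice differs from the obvious one by exactly the sign needed to recover $\theta(b)$.

\subsection{Earlier work}

Over number fields, Ichino--Prasanna \cite{IP} used theta lifts to realize the Jacquet--Langlands correspondence by Hodge classes. Correspondences between special fibres of different Shimura varieties are constructed in \cite{XZ,vHS}. They concern a fixed prime, whereas our legs are generic. The cycles of Harder--Langlands--Rapoport \cite{HLR} detect base change inside a single Hilbert modular surface.

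Over function fields, Zarhin's isogeny theorem \cite{Zar} gives correspondences between Drinfeld modular \emph{curves}. Logan--Weinstein \cite{LoW} relate spaces of shtukas to powers of certain special elliptic surfaces. The higher theta series of Feng--Yun--Zhang \cite{FYZ} carry legs on one member of a dual pair.

Our construction was suggested by Lysenko's theta sheaf and its Hecke property \cite{Lys06,Lys11}, together with the principle that special cycles are traces of correspondences between sheaves \cite{LiW,Wan}. The proof does not use these works. It does use the square root Euler class of Edidin--Graham \cite{EG}, localized in the spirit of Oh--Thomas \cite{OT}. The bundle $\cQ$ is a form of the Maslov index in the sense of Kashiwara \cite{LV} and T.~Thomas \cite{Tho}. The description of quadratic base change as a theta lift is the classical Doi--Naganuma lifting \cite{DN,Kud}.

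\section{Notation and terminology}

\subsection{Notation related to function fields}
Put $k=\overline\F_q$ and $\A=\A_K$. Fix a prime $\ell\nmid q$ and an isomorphism $\Ql\cong\C$. Cycles have coefficients in this field. Fix a nonzero rational differential $\omega$ on $X$, and set $\res(a)=\sum_v\Tr\Res_v(a\omega)\in\F_q$ for $a\in\A$. Fix a nontrivial additive character $\psi$ of $\F_q$, and let $\chi$ be the quadratic character of $\F_q^\times$.

When we consider $\F_{q^r}$-points of a moduli space, all adelic objects are formed for the curve $X_{\F_{q^r}}$, and $\psi,\chi$ stand for $\psi\circ\Tr$ and $\chi\circ\Nm$.

\subsection{Notation related to quadratic forms}
We write $A(v)=v^tAv$ for a symmetric matrix $A$. For a quadratic form $A$ on $\F_q^d$, put $\g(A)=\sum_v\psi(A(v)/2)$. If $A$ has rank $t$ and its nondegenerate quotient has determinant $D$, then
\begin{equation}\label{eq: gauss}
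\g(A)=q^{d-t}\,\g_1^t\,\chi(D),\qquad\g_1=\sum_{z\in\F_q}\psi(z^2/2)\neq0.
\end{equation}

Let $(\cQ,Q)$ be a nondegenerate quadratic bundle of rank $2c$. Its maximal isotropic subspaces fall into two families, and these form a $\mu_2$-torsor $\ori(\cQ)$. At a point over a finite field, Frobenius acts on this torsor by $\chi((-1)^c\det Q)$. If $I,I_0\subset\cQ$ are maximal isotropic subbundles over a connected base, then by \cite[Theorem 1]{EG} their top Chern classes satisfy
\begin{equation}\label{eq: EG}
e(\cQ/I)=\pm e(\cQ/I_0)
\end{equation}
with rational coefficients. The sign is $+$ if $I$ and $I_0$ lie in the same family, and $-$ otherwise.

\subsection{Groups and bundles}
Let $W=L\oplus L^*$ be the standard symplectic space of dimension $2n$ over $K$, with $L,L^*$ Lagrangian, and let $G_1=\GSp(W)$. We treat two cases together.
\begin{itemize}
\item[(I)] $V$ is the split quadratic space of dimension $2m$ with $m\in\{n,n+1\}$, $G_2=\GSO(V)$, and $X'=X$.
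\item[(II)] $n=1$, $m=2$, and $K'/K$ is quadratic, with curve $X'$ regarded over $\F_q$. The space $V$ consists of the hermitian $2\times2$ matrices over $K'$, with the determinant form. The group $G_2=\Res_{K'/K}\GL_2$ acts by $v\mapsto\Nm(\det h)^{-1}hv\bar h^t$.
\end{itemize}
All these objects have evident models over $X$. Write $\nu$ for the similitude characters, and put
\[
G=\{(g_1,g_2)\in G_1\times G_2:\nu(g_1)\nu(g_2)=1\},\qquad M=W\otimes V,\qquad c=nm.
\]
The group $G$ preserves the symplectic form $\langle\ ,\ \rangle$ of $M$.

Let $S$ be a nonempty finite set of places containing the zeros and poles of $\omega$ and the branch points of $X'\to X$. Put $U=X-S$, with preimage $U'\subset X'$. Let $N$ be an effective divisor with support $S$, and let $\Bun_{i,N}$ be the stack of $G_i$-bundles of level $N$. In case (II), $\Bun_{2,N}$ classifies rank two bundles on $X'$ trivialized over the preimage of $N$.

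The product of the similitude line bundles gives a smooth map $\Bun_{1,N}\times\Bun_{2,N}\to\Pic_N$. Its fibre $\Bun_N$ over the origin is a smooth closed substack, and
\[
\Bun_N(\F_q)=G(K)\backslash G(\A)/\sK_N,
\]
where $\sK_N$ is the principal congruence subgroup. A point of $\Bun_N$ gives vector bundles $\cW$, $\cV$ and $\cM=\cW\otimes\cV$ on $X$.

\subsection{Shtukas}\label{ssec: shtukas}
A \emph{modification} $b_1$ of $b_0\in\Bun_N$ at $x\in U'$ consists of bundles
\[
\cW_0(-x)\subset\cW_1\subset\cW_0,\qquad\cV_0\subset\cV_1\subset\cV_0(x)
\]
such that $\mathfrak l=\cW_1/\cW_0(-x)$ is Lagrangian and $\mathfrak v=\cV_1/\cV_0$ is maximal isotropic, in a fixed family. Here $x$ also denotes its image in $X$. In case (II) the second datum is a subsheaf of colength one at $x$ of the bundle on $X'$, which induces a modification of $\cV_0$ of this shape. The bundle
\[
\cM_{01}=\cW_1\otimes\cV_0+\cW_0(-x)\otimes\cV_1
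\]
is fibrewise equal to $\cM_0\cap\cM_1$. It has colength $c$ in both, and $\cM_1/\cM_{01}=\mathfrak l\otimes\mathfrak v$. The modifications of $b_0$ at $x$ form a product $Y$ of a Lagrangian and an orthogonal Grassmannian, of dimension $n(n+1)/2+m(m-1)/2=c$.

\begin{lemma}\label{lem: euler}
The degree of $e(\mathfrak l\otimes\mathfrak v)$ on $Y$ is nonzero.
\end{lemma}

\begin{proof}
Work over $k$. A linear map $\phi\colon W\to V$ defines a section of $(\mathfrak l\otimes\mathfrak v)^\vee$, which vanishes where $\phi(\mathfrak l)\subset\mathfrak v$. For general $\phi$, the element $\phi^*\phi$ of $\mathfrak{sp}(W)$ is invertible with distinct eigenvalues. If $\phi(\mathfrak l)\subset\mathfrak v$, then $\phi^*(\mathfrak v)\subset\mathfrak l$, so $\mathfrak l$ is one of the $2^n$ Lagrangians stable under $\phi^*\phi$. For each of these, $\phi(\mathfrak l)$ is isotropic of dimension $n$. If $m=n+1$, it lies in exactly one $\mathfrak v$ of the given family. If $m=n$, half of these spaces belong to the given family. So the zero locus is finite and nonempty.
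\end{proof}

Let $\Hk$ classify tuples $(x,y,b_0,b_1,b_2)$ in which $b_1$ is a modification of $b_0$ at $x$ and of $b_2$ at $y$. The map $(b_0,x,y)\colon\Hk\to\Bun_N\times U'\times U'$ is smooth, with geometrically connected fibres. Let $\Delta\subset\Hk$ be the locus where $x=y$ and the two modifications coincide. It is a $Y$-bundle over $\Bun_N\times U'$.

The stack $\Sht_N$ classifies points of $\Hk$ together with an isomorphism $b_2\cong\Fr(b_0)$. It is smooth of relative dimension $2c$ over $U'\times U'$. The same definition for $G_i$ gives stacks $\Sht_{i,N}$. On their fibre product over $U'\times U'$, the product of the similitude bundles defines a map to the discrete set $\Pic_N(\F_q)$. Hence $\Sht_N$ is open and closed in this fibre product.

For $b\in\Bun_N(\F_q)$ and $x\in U'(k)$, the fibre $Y_{b,x}\cong Y$ of $\Delta$ maps naturally to $\Sht_{N,k}$. It is the product of the analogous varieties for $G_1$ and $G_2$.

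\section{Families of Lagrangians}

This section is linear algebra. We fix a symplectic space $(H,[\ ,\ ])$ over $\F_q$, a Lagrangian $\Lambda\subset H$, and a basis of $\Lambda$. Over an $\F_q$-scheme, a \emph{Lagrangian} means a Lagrangian subbundle of $H\otimes\cO$.

\subsection{Changing the complement}
Let $\Gamma,\Lambda'$ be Lagrangians, with $\Lambda'$ transverse to both $\Lambda$ and $\Gamma$. For a section $\lambda$ of $\Lambda\otimes\cO$, let $\gamma(\lambda)$ be the section of $\Gamma$ congruent to $\lambda$ modulo $\Lambda'$, and put
\[
A_{\Gamma,\Lambda'}(\lambda)=[\lambda,\gamma(\lambda)].
\]
If we identify $\Lambda'$ with $\Lambda^\vee\otimes\cO$, then $\Gamma$ is the graph of the symmetric matrix $A=A_{\Gamma,\Lambda'}$. In each fibre its kernel is $\Gamma\cap\Lambda$.

Any other common complement has the form $\Lambda''=\{a-Ca:a\in\Lambda'\}$ with $C$ symmetric. We have $\lambda+A\lambda\equiv(1+CA)\lambda$ modulo $\Lambda''$. Therefore $1+CA$ is invertible, and
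\begin{equation}\label{eq: change}
A_{\Gamma,\Lambda''}\big((1+CA)\lambda\big)=(A+ACA)(\lambda).
\end{equation}
The matrix $1+CA$ is the identity on $\ker A$. So over a finite field, \eqref{eq: gauss} gives
\begin{equation}\label{eq: change gauss}
\g(A_{\Gamma,\Lambda''})=\chi(\det(1+CA))\,\g(A_{\Gamma,\Lambda'}).
\end{equation}

\begin{lemma}\label{lem: isometry}
Suppose that the base is the spectrum of a semilocal $k$-algebra with all residue fields equal to $k$. Suppose that $C=0$ and $A\ne0$ at every closed point. Then over a finite \'etale cover of constant positive degree there is an invertible matrix $R$ such that
\[
A_{\Gamma,\Lambda''}(R\lambda)=A(\lambda),\qquad(\det R)^2=\det(1+CA),
\]
and such that $R$ is the identity on $\ker A$ at every closed point.
\end{lemma}

\begin{proof}
The vectors $u\in\Lambda\otimes k$ for which $A(u)$ is a unit form a dense open set. So we can choose such vectors $u_j$ for which the $u_ju_j^t$ form a basis of the symmetric matrices. Write $C=\sum c_ju_ju_j^t$, with each $c_j$ in the Jacobson radical. Let $C_j$ be the $j$th partial sum, and put
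\[
A_j=A+AC_jA,\qquad w_j=(1+C_{j-1}A)^{-1}u_j,\qquad\alpha_j=A_{j-1}(w_j).
\]
Then $\alpha_j$ is a unit and $Au_j=A_{j-1}w_j$. It follows that
\[
A_j=A_{j-1}+c_jA_{j-1}w_jw_j^tA_{j-1},\qquad\det(1+C_jA)=(1+c_j\alpha_j)\det(1+C_{j-1}A).
\]
Adjoin a square root $s_j$ of the unit $1+c_j\alpha_j$, and set
\[
R_j=1+\frac{s_j-1}{\alpha_j}\,w_jw_j^tA_{j-1}.
\]
Then $R_j^tA_{j-1}R_j=A_j$ and $\det R_j=s_j$. The product $R'=R_1R_2\cdots$ therefore satisfies $R'^tAR'=A+ACA$ and $(\det R')^2=\det(1+CA)$. By \eqref{eq: change}, the matrix $R=(1+CA)R'^{-1}$ has the required properties.
\end{proof}

\begin{lemma}\label{lem: twisted gauss}
Let $A$ be a quadratic form on $\Lambda$. Let $R\in\GL(\Lambda\otimes k)$ preserve $A$ and act as the identity on $\ker A$. Write $v^{(q)}$ for the coordinatewise $q$th power of $v\in\Lambda\otimes k$. Then
\[
\sum_{v^{(q)}=Rv}\psi(A(v)/2)=\det R\cdot\g(A),
\]
where $\det R=\pm1$.
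\end{lemma}

\begin{proof}
By Lang's theorem the solutions form an $\F_q$-structure on $\Lambda\otimes k$, on which $A$ takes values in $\F_q$. Dividing by the kernel, we may assume that $A$ is nondegenerate. The set of solutions is $T\Lambda$ for some invertible $T$ with $T^{(q)}=RT$. So the determinant of the form is multiplied by $(\det T)^2$. Its quadratic character is $(\det T)^{q-1}=\det R$. Now use \eqref{eq: gauss}.
\end{proof}

\subsection{The quadratic bundle of a chain}\label{ssec: chain}
Let $\Gamma_0,\Gamma_1,\Gamma_2$ be Lagrangians whose fibrewise intersections $\Gamma_{01}=\Gamma_0\cap\Gamma_1$ and $\Gamma_{12}=\Gamma_1\cap\Gamma_2$ are subbundles of corank $c$. Let $\Lambda'$ be a Lagrangian transverse to $\Lambda$, $\Gamma_0$ and $\Gamma_2$. It need not be transverse to $\Gamma_1$. Write $s\mapsto s^0$ for the projection onto $\Gamma_0$ along $\Lambda'$. Define a vector bundle of rank $2c$ by
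\[
\cQ=(\Gamma_1\oplus\Gamma_2)\big/\{(\alpha+\alpha',-\alpha'):\alpha\in\Gamma_{01},\ \alpha'\in\Gamma_{12}\},
\]
and put
\[
Q(\gamma_1,\gamma_2)=[s^0,s]-[\gamma_1,\gamma_2],\qquad s=\gamma_1+\gamma_2.
\]
For $\lambda\in\Lambda\otimes\cO$, let $\ev\lambda$ be the class of $(0,\gamma)$, where $\gamma\in\Gamma_2$ is congruent to $\lambda$ modulo $\Lambda'$.

\begin{lemma}\label{lem: chain}
(i) The form $Q$ descends to $\cQ$, and $Q(\ev\lambda)=A_{\Gamma_2,\Lambda'}(\lambda)-A_{\Gamma_0,\Lambda'}(\lambda)$.

(ii) On the locus where $\Gamma_2=\Gamma_0$, the form $Q$ is nondegenerate. The image $I_0$ of $\Gamma_2$ is maximal isotropic there, and $\cQ/I_0=\Gamma_1/\Gamma_{01}$.
\end{lemma}

\begin{proof}
(i) Adding $(\alpha',-\alpha')$ changes neither term of $Q$. Adding $(\alpha,0)$ adds $[\alpha,\gamma_2]$ to both $[s^0,s]$ and $[\gamma_1,\gamma_2]$. So $Q$ descends. Write $\gamma=\lambda+a_2$ and $\gamma^0=\lambda+a_0$ with $a_i\in\Lambda'$. Then $Q(0,\gamma)=[\gamma^0,\gamma]=[\lambda,a_2]-[\lambda,a_0]$, which is the stated formula.

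(ii) Here $\cQ=\Gamma_1/\Gamma_{01}\oplus\Gamma_0/\Gamma_{01}$ and $Q(\gamma_1,\gamma_2)=[\gamma_1^0,\gamma_1]+2[\gamma_2,\gamma_1]$. The symplectic form pairs the two summands perfectly.
\end{proof}

\section{Theta functions in families}

In this section we express a theta function as a Gauss sum depending algebraically on the bundle. We then determine the torsor $\ori(\cQ)$ near $\Delta$, by comparing values of theta functions over all finite extensions of $\F_q$.

\subsection{Recollections on the Weil representation}
Give $M_\A$ the $\F_q$-valued symplectic form $[a,a']=\res\langle a,a'\rangle$. Then $M_K$ is Lagrangian, and so is $P_\A$, where $P=L\otimes V$. Let $\cS$ be the space of locally constant functions $F$ on $M_\A$, with compact support modulo $P_\A$, such that $F(p+a)=\psi(-[p,a]/2)F(a)$ for $p\in P_\A$. Restriction identifies $\cS$ with the Schwartz space of $(L^*\otimes V)_\A$. The operators
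\[
(\rho(a')F)(a)=\psi([a,a']/2)\,F(a+a')
\]
satisfy $\rho(a)\rho(a')=\psi([a,a']/2)\rho(a+a')$. The functional $\Theta(F)=\sum_{a\in M_K/P_K}F(a)$ is invariant under $\rho(M_K)$.

For a compact open Lagrangian subspace $\wt\Lambda\subset M_\A$, the vectors fixed by $\rho(\wt\Lambda)$ form a line. It is spanned by the function supported on $P_\A+\wt\Lambda$ with values
\begin{equation}\label{eq: vacuum}
p+\lambda\mapsto\psi(-[p,\lambda]/2).
\end{equation}
For $v\notin S$ we write $\varphi_v^0$ for the corresponding local vector attached to $M(\cO_v)$. It is the characteristic function of $(L^*\otimes V)(\cO_v)$.

The Weil representation $\w$ of $G(\A)$ on $\cS$ is unitary and has the following standard properties. See \cite{Wei}, and \cite{HK,Rob} for the extension to similitudes.
\begin{itemize}
\item[(W1)] We have $\w(g)\rho(a)\w(g)^{-1}=\rho(ga)$, and $\w(g)$ commutes with $F(a)\mapsto F(-a)$. The functional $\Theta$ is $G(K)$-invariant.
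\item[(W2)] If $g=(g_1,g_2)$ and $g_1$ preserves $L$, then
\[
(\w(g)F)(a)=\chi_V(\det g_1|_L)\,\big|\det g|_P\big|^{1/2}F(g^{-1}a).
\]
Here $\chi_V$ is trivial in case (I), and is the character of $K'/K$ in case (II).
\item[(W3)] For $v\notin S$, the group $G(\cO_v)$ fixes $\varphi_v^0$.
\end{itemize}
The theta function of $\varphi\in\cS$ is $\theta_\varphi(g)=\Theta(\w(g)\varphi)$.

\subsection{A finite model}\label{ssec: finite}
For $j$ large put
\[
\Lambda^-=\prod_{v\in S}\varpi_v^jM(\cO_v)\times\prod_{v\notin S}M(\cO_v).
\]
Let $\Lambda^+\supset\Lambda^-$ be its orthogonal, and let $H=\Lambda^+/\Lambda^-$. A tilde denotes the preimage in $\Lambda^+$ of a subspace of $H$. The space $\cS_H$ of $\Lambda^-$-fixed vectors is the irreducible representation of the Heisenberg group of $H$ with central character $\psi$. We assume:
\begin{itemize}
\item[(a)] $N$ is so large that $\Lambda^+(-N)\subset\Lambda^-$.
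\end{itemize}

Then $\sK_N$ acts trivially on $H$, so it acts on $\cS_H$ by a character. This character is trivial. Outside $S$ this is (W3). At $S$, evaluating (W2) at $a=0$ shows that it is trivial on the stabilizer of $L$, since $\chi_V$ is tamely ramified. Conjugating by a Weyl element of $\Sp(W)$ gives the same for the opposite unipotent radical, and these two subgroups generate. The argument applies over every $\F_{q^r}$. So for $b\in\Bun_N(\F_{q^r})$ represented by $g$, the functional
\[
\Theta_b=\Theta\circ\w(g)|_{\cS_H}
\]
depends only on $b$.

The lattices $\Lambda^\pm$ define Serre dual vector bundles $\cM^-\subset\cM^+$ on $X\times\Bun_N$, equal to $\cM$ over $U$. The level structure identifies the sections of $\cM^+/\cM^-$ with $H\otimes\cO$. Let $B\subset\Bun_N$ be an open substack such that:
\begin{itemize}
\item[(b)] $B$ is an affine scheme, and at each geometric point of $B$ all line subbundles of $\cM^-$ have degree less than $-2$.
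\end{itemize}
On $B$ we have $H^0(\cM^-)=0=H^1(\cM^+)$, and hence an exact sequence
\[
0\to H^0(\cM^+)\to H\otimes\cO_B\to H^1(\cM^-)\to0.
\]
By the residue theorem and Serre duality, $\Gamma=H^0(\cM^+)$ is a Lagrangian over $B$. Adelically $\Gamma_b=g^{-1}M_K\cap\Lambda^+$, so $\Theta_b$ is invariant under $\rho(\Gamma_b)$.

Now fix a Lagrangian $\Lambda\subset H$ and a finite set $\Sigma\subset B(\F_q)$. We allow ourselves to shrink $B$ around $\Sigma$. Two Lagrangians over a field have a common Lagrangian complement, as one sees in a symplectic basis adapted to both. The complements of $\Lambda$ form an affine space. So the Chinese remainder theorem gives, after shrinking $B$, a Lagrangian $\Lambda'$ over $B$ transverse to $\Lambda$ and $\Gamma$. For $b\in B(\F_{q^r})$ represented by $g$, we then have
\begin{equation}\label{eq: direct}
M_\A=g^{-1}M_K\oplus\wt\Lambda'_b.
\end{equation}

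Let $e_\Lambda\in\cS_H$ be the vector \eqref{eq: vacuum}. For a Lagrangian $\Lambda''$ transverse to $\Lambda$, put $e_{\Lambda''}=\sum_{a\in\Lambda''}\rho(a)e_\Lambda$. This vector is fixed by $\Lambda''$, and its average over $\Lambda$ is $e_\Lambda$. Suppose that $\Lambda''$ is also transverse to $\Gamma_b$. Writing $\lambda\in\Lambda$ as the difference of $\gamma(\lambda)\in\Gamma_b$ and an element of $\Lambda''$, we find
\[
\Theta_b(\rho(\lambda)e_{\Lambda''})=\psi(A_{\Gamma_b,\Lambda''}(\lambda)/2)\,\Theta_b(e_{\Lambda''}).
\]
Averaging over $\lambda$ gives
\begin{equation}\label{eq: theta gauss}
\Theta_b(e_\Lambda)=q^{-r\dim\Lambda}\,\g(A_{\Gamma_b,\Lambda''})\,\Theta_b(e_{\Lambda''}).
\end{equation}

\subsection{The sign of the theta function}
Put $u(b)=\Theta_b(e_{\Lambda'_b})$.

\begin{proposition}\label{prop: sign}
After shrinking $B$ around $\Sigma$, there is a unit $\delta\in\cO(B)^\times$ with the following property. For every $r\ge1$, the function $u(b)\chi(\delta(b))$ on $B(\F_{q^r})$ is nonzero and depends only on the connected component of $B$ containing $b$.
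\end{proposition}

\begin{proof}
\emph{Step 1: a Lagrangian subbundle of $\cW$.} Let $\cE$ be a bundle of rank $d\ge2$ on $X\times B$, with a nowhere vanishing section along $N\times B$. Let $D$ be a divisor on $U$ of large degree. For $b\in\Sigma$, consider the sections of $\cE_b(D)$ extending the given one. By Riemann--Roch and the usual sieve, the proportion of them with no zero tends to $\prod_{v\notin S}(1-q_v^{-d})>0$. Choose one such section for each $b\in\Sigma$. As $H^1(\cE(D-N))=0$, these lift to a section over $X\times B$ extending the given one. After shrinking $B$ it has no zero.

Apply this to $\cW$ and the first basis vector of $L$. Then apply it to the orthogonal of the resulting line modulo that line, and continue. We obtain a Lagrangian subbundle $\cL\subset\cW$ on $X\times B$ which equals $L$ along $N$, and for which the class of $\det\cL$ in $\Pic_N$ is constant.

Using trivializations adapted to $\cL$, we can represent each $b\in B(\F_{q^r})$ by an element $g$ such that $g_1$ preserves $L$. The character $\chi_V$ factors through $\Pic_N$, and degrees are locally constant. So the scalar in (W2) depends only on $r$ and the component of $b$.

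\emph{Step 2: $u(b)$ as a Gauss sum.} By (W2) and \eqref{eq: vacuum}, $u(b)$ is this scalar times
\[
\sum_{(a,\lambda')}\psi(J(a,\lambda')/2),\qquad J(a,\lambda')=[a,\lambda']-[p,\lambda].
\]
The sum runs over those $a\in g^{-1}M_K/g^{-1}P_K$ and $\lambda'\in\wt\Lambda'_b/\Lambda^-$ for which we can write
\begin{equation}\label{eq: quadruple}
a+\lambda'=p+\lambda,\qquad p\in P_\A,\quad\lambda\in\wt\Lambda.
\end{equation}
Let $\cP\subset\cM^+$ be the subbundle determined by $\cL\otimes\cV$, and let $\bar P$ be the image of $P_\A\cap\Lambda^+$ in $H$. The set of summation is the fibre at $b$ of
\[
\cN=\ker\Big(H^0(\cM^+/\cP)\oplus\Lambda'\longrightarrow\big(H/(\bar P+\Lambda)\big)\otimes\cO_B\Big).
\]
This is a vector bundle on $B$, because $H^1(\cM^+/\cP)=0$ and $\Lambda'$ surjects onto the target.

The function $J$ comes from a quadratic form on $\cN$. To see this, split $\cM^+\to\cM^+/\cP$ over the affine scheme $U\times B$. Trivialize the bundles on the formal neighbourhood of $S\times B$, compatibly with $\cL$ and the level structure; this is possible because $B$ is affine. We may then take $p=0$ outside $S$, and choose $a,\lambda',p,\lambda$ at $S$ to depend $\cO_B$-linearly on a section of $\cN$. Now $J$ is a sum of residues at $S$.

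\emph{Step 3: $J$ is nondegenerate.} By \eqref{eq: direct}, every pair $(p_1,\lambda_1)\in P_\A\times\wt\Lambda$ occurs in a relation \eqref{eq: quadruple}. The symmetric bilinear form attached to $J$ takes two such relations to
\[
[a,\lambda'_1]-[p,\lambda_1]=[a,p_1]+[a-p,\lambda_1].
\]
Suppose this vanishes for all $(p_1,\lambda_1)$. Then $a\in P_\A$ and $a-p\in\wt\Lambda$. So $a\in g^{-1}P_K$ and $\lambda'\in\wt\Lambda\cap\wt\Lambda'_b=\Lambda^-$, which means that $(a,\lambda')=0$ in $\cN_b$.

Shrink $B$ so that $\cN$ is free, and let $\delta$ be the determinant of $J$ in a basis. The proposition follows from \eqref{eq: gauss}.
\end{proof}

\subsection{Existence of an orientation}
Consider the open subscheme of $\Hk$ where $b_0,b_2\in B$. By (b), the bundles $(\cM_0+\cM_1)^-\subset\cM_0^-(x)$ and $(\cM_1+\cM_2)^-\subset\cM_2^-(y)$ have no nonzero sections. By Serre duality, the Lagrangians $\Gamma_i=H^0(\cM_i^+)$ therefore form a chain as in \S\ref{ssec: chain}, with
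\begin{equation}\label{eq: quotient}
\Gamma_{01}=H^0(\cM_{01}^+),\qquad\Gamma_1/\Gamma_{01}=\mathfrak l\otimes\mathfrak v.
\end{equation}

For $i=0,2$, let $\Lambda'_i$ and $\delta_i$ be the pullbacks of $\Lambda'$ and $\delta$ along $b_i$. Where $\Lambda'_0$ is transverse to $\Gamma_2$, we form $(\cQ,Q)$ using $\Lambda'_0$. Let $\Omega$ be the open set where this transversality holds and $Q$ is nondegenerate. By Lemma \ref{lem: chain}(ii), it contains the part $\Delta_B$ of $\Delta$ lying over $B$.

On $\Omega$, put $A=A_{\Gamma_2,\Lambda'_0}$, and let $C$ be the symmetric matrix which changes $\Lambda'_0$ into $\Lambda'_2$. Both depend only on $(b_0,b_2)$. Consider the unit
\[
d=\frac{\delta_2}{\delta_0}\det(1+CA).
\]
Let $\tau$ be the product of $\ori(\cQ)$ with the $\mu_2$-torsor of square roots of $d$. On $\Delta_B$ we have $d=1$, so the isotropic subbundle $I_0$ trivializes $\tau$ there.

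\begin{proposition}\label{prop: orientation}
This trivialization extends to a trivialization of $\tau$ over $\Omega_k$.
\end{proposition}

\begin{proof}
The scheme $\Omega_k$ is smooth. By \S\ref{ssec: shtukas}, each of its components meets $\Delta_{B,k}$ in a connected or empty set. So it is enough to prove that $\tau$ is trivial on each component. If it were not, then by the Lang--Weil estimate both signs would occur as Frobenius elements at $\F_{q^r}$-points of any dense open subset, for suitable $r$. We show that the sign is constant on the points of a component at which $x$ and $y$ have distinct images in $X$.

Take such a point, and represent $b_0$ by $g$. Then $b_2$ is represented by $gt$ with $t=t_xt_y$, where
\[
t_x\in G(\cO_x)\mu(\varpi_x)G(\cO_x),\qquad t_y\in G(\cO_y)\mu(\varpi_y)^{-1}G(\cO_y).
\]
Here $\mu$ is the cocharacter describing a modification, chosen to preserve $L$ and $L^*$. Put $e=e_{\Lambda'_0}$ and $E=t\wt\Lambda'_0/(t\wt\Lambda'_0\cap\wt\Lambda'_0)$. The vector $\w(t)e$ is fixed by $t\wt\Lambda'_0$, so
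\[
\w(t)e=\kappa\sum_{z\in E}\rho(z)e,\qquad\kappa=\frac{(\w(t)e,e)}{(e,e)}.
\]
The legs are rational points of $U'$, so $\chi_V$ is trivial at $x$ and $y$. By (W2) and (W3), $\kappa$ is then a positive multiple of an inner product of two characteristic functions of lattices. Thus $\kappa>0$.

Write $z=z_K+z'$ according to \eqref{eq: direct}. Then $\rho(z)=\psi(-[z_K,z]/2)\rho(z_K)\rho(z')$, and so
\begin{equation}\label{eq: hecke gauss}
\Theta_{b_2}(e)=\kappa\,u(b_0)\sum_{z\in E}\psi(-[z_K,z]/2).
\end{equation}

We claim that $E$, with the form $z\mapsto[z_K,z]$, is isometric to $(\cQ,Q)$. By (b), $H^1((\cM_0\cap\cM_2)^+)=0$. Hence $\Gamma_2$ surjects onto $E=\cM_2/(\cM_0\cap\cM_2)$, which has dimension $2c$. The kernel is $\Gamma_{01}\cap\Gamma_{12}$. This is also the kernel of the map $\Gamma_2\to\cQ$, $\gamma\mapsto(0,\gamma)$, so we may identify $E$ with $\cQ$. The class of $\gamma\in\Gamma_2$ is represented by the adele $z$ which equals $\gamma$ at $x$ and $y$, and is zero elsewhere. For this adele $z_K=\gamma-\gamma^0$. The residue theorem gives
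\[
[z_K,z]=-(\Res_x+\Res_y)\langle\gamma^0,\gamma\rangle\omega=\sum_{v\in S}\Tr\Res_v\langle\gamma^0,\gamma\rangle\omega=Q(0,\gamma),
\]
which proves the claim.

So the sum in \eqref{eq: hecke gauss} is $\g_1^{2c}\chi(\det Q)$. On the other hand, we may apply \eqref{eq: theta gauss} at $b_2$ with either $\Lambda'_0$ or $\Lambda'_2$. Comparing the results by \eqref{eq: change gauss} gives $u(b_2)=\chi(\det(1+CA))\,\Theta_{b_2}(e)$. Altogether
\[
\frac{u(b_2)}{u(b_0)}=\kappa\,\g_1^{2c}\,\chi(\det Q)\,\chi(\det(1+CA)).
\]
By Proposition \ref{prop: sign}, the left side is $\chi(\delta_2/\delta_0)$ times a nonzero constant which depends only on $r$ and the component. As $\kappa>0$, the sign $\chi(d\det Q)$ is constant, as required.
\end{proof}

\section{Construction of the cycles}

\begin{theorem}\label{thm: theta}
In either case (I) or (II), let $\varphi=\varphi_S\otimes\bigotimes_{v\notin S}\varphi_v^0\in\cS$ be fixed by $\sK_N$. Let $\Sigma\subset\Bun_N(\F_q)$ be finite. Then there is a cycle $Z$ of codimension $c$ on $\Sht_{N,k}$ such that
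\[
\deg(Z|_{Y_{b,x}})=\theta_\varphi(b)\qquad\text{for all }b\in\Sigma\text{ and }x\in U'(k).
\]
\end{theorem}

\begin{proof}
\emph{Step 1: reductions.} We may enlarge $N$, keeping its support, and replace $\Sigma$ by its preimage. Indeed, the map between the two stacks of shtukas is finite \'etale. Its pullback to $Y_{b,x}$ is a disjoint union of varieties $Y_{b',x}$ with $b'$ above $b$, whose number is independent of $b$. So we can push forward and divide by this number.

For large $j$ we have $\varphi\in\cS_H$. By (W1), odd functions have vanishing theta function, so we may assume that $\varphi$ is even. Identify $\cS_H$ with the functions on $H/\bar P$. A function of the form $\psi\circ(\text{quadratic form})$ is a vector $e_\Lambda$. These functions span the even functions, because quadratic forms separate vectors up to sign and distinct characters of the group of quadratic forms are linearly independent. By linearity we may therefore assume that $\varphi=e_\Lambda$.

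Now keep $\wt\Lambda$ fixed and increase $j$. The bundles underlying $\Sigma$ do not change when the level is enlarged. So for large $j$ they satisfy the inequality in (b). Moreover $\dim\Gamma_b\cap\Lambda$ stays bounded, for all level structures, by the dimension of $H^0(\cM^+)$ for the original $j$, while $\dim\Lambda$ grows. So we can arrange that $\Gamma_b\ne\Lambda$ for all $b\in\Sigma$.

Finally, enlarge $N$ so that (a) holds and $\Sigma$ lies in a quasi-projective open subscheme of $\Bun_N$. The latter is possible because a finite type Harder--Narasimhan truncation becomes quasi-projective at large level \cite[\S3]{Var}. We are now in the situation of \S\ref{ssec: finite}, and have $B$, $\Lambda'$, $\delta$ and $\Omega$.

It suffices to construct $Z$ on an open subscheme of $\Sht_{N,k}$ containing the $Y_{b,x}$ for $b\in\Sigma$, since we can then take its closure.

\emph{Step 2: an Artin--Schreier equation.} The matrices $A$ and $C$ are defined near the diagonal of $(B\times B)_k$. At the point $(b,b)$, for $b\in\Sigma$, we have $C=0$ and $A\ne0$. So Lemma \ref{lem: isometry} provides a matrix $R$ on a finite \'etale cover, of degree $d_1$ say, of a neighbourhood of these points. Let $\cU\subset\Sht_{N,k}$ be the open subscheme lying over this neighbourhood and over $\Omega_k$. It contains the $Y_{b,x}$ for $b\in\Sigma$. Let $\cU_1\to\cU$ be the pullback of the cover, and put
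\[
\cU_2=\{v\in\Lambda\otimes\cO_{\cU_1}:v^{(q)}=Rv\}.
\]
This is finite \'etale over $\cU_1$.

Put $A_0=A_{\Gamma_0,\Lambda'_0}$. It is pulled back along $b_0$ from a matrix over the $\F_q$-scheme $B$. On $\cU$ we have $b_2=\Fr(b_0)$, so
\[
A_{\Gamma_2,\Lambda'_2}=A_0^{(q)},\qquad\delta_2=\delta_0^q.
\]
By Lemmas \ref{lem: isometry} and \ref{lem: chain}(i), the function $a=A_0(v)$ on $\cU_2$ satisfies
\begin{equation}\label{eq: AS}
a^q=A_{\Gamma_2,\Lambda'_2}(Rv)=A(v)=a+Q(\ev v).
\end{equation}

\emph{Step 3: the cycle.} On $\cU_1$ the unit $d$ has the square root
\[
\varepsilon=\delta_0^{(q-1)/2}\det R.
\]
Combined with Proposition \ref{prop: orientation}, this gives a section of $\ori(\cQ)$. Let $F\to\cU_2$ be the smooth projective bundle of maximal isotropic subspaces in the corresponding family, and let $I\subset\cQ$ be the universal subbundle. Choose a class $h$ in the rational Chow ring of $F$ whose direct image on $\cU_2$ is $1$. A suitable multiple of a power of a relatively ample class will do.

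Let $F^0\subset F$ be the zero scheme of the section $\ev v$ of the rank $c$ bundle $\cQ/I$. On $F^0$ we have $Q(\ev v)=0$, hence $a^q=a$ by \eqref{eq: AS}. Thus $F^0$ is the disjoint union of the subschemes $F^0_\alpha=\{a=\alpha\}$, for $\alpha\in\F_q$. The localized top Chern class of the section \cite[\S14.1]{Ful} decomposes accordingly into classes $z_\alpha$ supported on $F^0_\alpha$. Let $Z_0$ be the direct image on $\cU$ of
\[
h\cdot\sum_{\alpha\in\F_q}\psi(\alpha/2)\,z_\alpha.
\]
It has codimension $c$.

\emph{Step 4: intersection numbers.} Fix $b\in\Sigma$ and $x\in U'(k)$, and write $A_b=A_{\Gamma_b,\Lambda'_b}$. The constructions in Step 3 commute with restriction to $Y_{b,x}$. This variety maps to the single point $(b,b)$ of $(B\times B)_k$. So its preimage in $\cU_2$ is a disjoint union of copies of $Y_{b,x}$, on each of which $R$ and $v$ are constant.

On such a copy $a$ is the constant $A_b(v)\in\F_q$. The weighted sum of the $z_\alpha$ therefore restricts to $\psi(A_b(v)/2)\,e(\cQ/I)$. Moreover $\varepsilon=\chi(\delta(b))\det R=\pm1$ there. By the normalization in Proposition \ref{prop: orientation}, the chosen family contains $I_0$ exactly when $\varepsilon=1$. So by \eqref{eq: EG}, Lemma \ref{lem: chain}(ii) and \eqref{eq: quotient}, the copy contributes
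\[
\psi(A_b(v)/2)\,\chi(\delta(b))\det R\cdot e(\mathfrak l\otimes\mathfrak v).
\]
When we sum over $v$ by Lemma \ref{lem: twisted gauss}, the two factors $\det R$ cancel. Summing over the $d_1$ sheets of $\cU_1$ then gives
\[
\deg(Z_0|_{Y_{b,x}})=d_1\,\chi(\delta(b))\,\g(A_b)\deg e(\mathfrak l\otimes\mathfrak v).
\]
By \eqref{eq: theta gauss}, Proposition \ref{prop: sign} and Lemma \ref{lem: euler}, this is $\theta_\varphi(b)$ times a nonzero constant which depends only on the component of $B$ containing $b$. Rescaling $Z_0$ over each component of $B$ finishes the proof.
\end{proof}

\section{Base change}

We now work in case (II) and deduce Theorem \ref{thm: BC}.

\subsection{Cohomology of shtukas of rank two}\label{ssec: cohomology}
Let $\Xi$ be the central subgroup generated by an idele of nonzero degree. Let $\cH$ be the sheaf of compactly supported cohomology groups $H^2_c(-,\Ql(1))$ of the family of rank two shtukas of level $N$ modulo $\Xi$. It is a sheaf on $(X-N)^2$. For a $\Xi$-invariant cusp form $f$ and a point $x$, put
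\[
\cre(f)=\sum_bf(b)\,[Y_{b,x}/\Aut(b)]\in\cH_{(x,x)}.
\]
Here $b$ runs over the rank two bundles of level $N$ modulo $\Xi$, and $Y_{b,x}\cong\mathbf P^1$. The sum is finite, since cusp forms of a given level have uniformly finite support modulo $\Xi$. We use the following known results.
\begin{itemize}
\item[(H1)] The sheaf $\cH$ is a union of lisse sheaves \cite{Xue}.
\item[(H2)] For each cuspidal $\pi$ trivial on $\Xi$, the Hecke eigenspace $\cH(\pi)$ is isomorphic to $\pi^N\otimes(\sigma\boxtimes\sigma^\vee)$, compatibly with Hecke operators and change of level. It is pure of weight zero. See \cite{Dri,Laf02}, and \cite{LZ} for the statement without semisimplification. We normalize $\pi\mapsto\sigma$ accordingly.
\item[(H3)] Up to a nonzero scalar, $\cre$ is the creation operator of \cite{Laf18}. In particular it maps $\pi^N$ into $\cH(\pi)_{(x,x)}$.
\item[(H4)] Let $\sS^\circ$ be a sufficiently large Harder--Narasimhan truncation of the generic fibre. The kernel and cokernel of $H^2_c(\sS^\circ,\Ql(1))\to\cH$, and the quotient $\cH/\bigoplus_\pi\cH(\pi)$, have only characters as Jordan--H\"older factors for the Galois action. See \cite{Dri} and \cite[\S\S VI.2--VI.3]{Laf02}.
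\end{itemize}

We write $\Xi'$ and $\cH'$ for the analogous objects on $X'$, with $\Xi$ and $\Xi'$ acting trivially on $\pi$ and $\pi'$. If $K'=K\F_{q^2}$, we restrict $\Sht_{2,N}$ to the component $U'\times_{\F_{q^2}}U'$ of its base. Over it, a shtuka consists of two bundles, one of which is the Frobenius twist of the other. So we recover the usual shtukas for the curve $X'$ over $\F_{q^2}$.

\subsection{Non-vanishing of the theta lift}
The next lemma is the usual computation of the Fourier coefficients of a theta lift, as in \cite{Ral}. We include it because the references treat number fields. Write $\A'=\A_{K'}$.

\begin{lemma}\label{lem: nonvanishing}
Let $K'/K$ be quadratic, and suppose that $\sigma'$ is irreducible. For $f\in\pi$ and $\varphi\in\cS$, the function
\[
F(h)=\int_{\SL_2(K)\backslash\SL_2(\A)}f(g)\,\theta_\varphi(g,h)\,dg
\]
is a cusp form on $\SL_2(\A')$. It is nonzero for some $f$ and $\varphi$.
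\end{lemma}

\begin{proof}
The space $V$ is the sum of a hyperbolic plane and $V_0=(K',-\Nm)$. A partial Fourier transform turns $\w(g,h)\varphi$ into a Schwartz function $\Phi_{g,h}$ on $W_\A\oplus V_{0,\A}$, and
\[
\theta_\varphi(g,h)=\sum_{w\in W,\ v\in V_0}\Phi_{g,h}(w,v).
\]
In this model $\SL_2(\A)$ acts linearly on the first variable, and by the Weil representation $\w_0$ of $V_0$ on the second.

The terms with $w=0$ form a theta series of $V_0$ in the variable $g$. We claim that it pairs trivially with $f$. At almost every place inert in $K'$, the spherical vectors of $\w_0$ form a line. Evaluation at $0$ maps this line injectively to the principal series of $\SL_2$ induced from the unramified quadratic character. A nonzero pairing would therefore force the Frobenius eigenvalues of $\sigma$ to have ratio $-1$ at almost all inert places. This would give $\sigma\cong\sigma\otimes\chi_V$, contradicting the irreducibility of $\sigma'$.

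The nonzero $w$ form the orbit of a generator $w_0$ of $L$. Its stabilizer is a unipotent group $\mathsf N=\{n(t)\}$. Unfolding gives
\[
F(h)=\sum_{v\in V_0}\int_{\mathsf N(\A)\backslash\SL_2(\A)}f_v(g)\,\Phi_{g,h}(w_0,v)\,dg,
\]
where $f_v$ is a Fourier coefficient of $f$ along $\mathsf N$, whose index is a fixed nonzero multiple of $\Nm v$. The upper unipotent subgroup of $\SL_2(\A')$ is identified with $V_{0,\A}$, and acts on the $v$th term by the character dual to $v$. So this is the Fourier expansion of $F$. As $f_0=0$, the form $F$ is cuspidal.

Finally take $v=1$, $h=1$ and $\Phi_{1,1}=\Phi_1\otimes\Phi_0$. The map $g\mapsto g^{-1}w_0$ identifies $\mathsf N(\A)\backslash\SL_2(\A)$ with a subset of $W_\A$ of positive measure, and the invariant measure with additive Haar measure. The coefficient for $v=1$ is then the integral of $\Phi_1$ against the locally integrable function $f_1(g)\,(\w_0(g)\Phi_0)(1)$. Since $\pi$ is generic, we can choose $f$ and $\Phi_0$ so that this function is nonzero near $g=1$. Then the integral is nonzero for some $\Phi_1$.
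\end{proof}

\subsection{Quadratic extensions}

\begin{lemma}\label{lem: one suffices}
To prove Theorem \ref{thm: BC} for $\pi$ and $K'/K$, it is enough to find one pair of levels and one cycle $Z$ with $\langle\ ,\ \rangle_Z\neq0$.
\end{lemma}

\begin{proof}
Pullback gives such a cycle at all deeper levels. Hecke correspondences are finite \'etale over $\eta$, so they act on cycles. The forms $\beta$ induced by cycles are therefore stable under the two Hecke algebras. These algebras act irreducibly on the finite-dimensional space $\pi^N\otimes(\pi'^\vee)^{N'}$, so every $\beta$ occurs at deep level. A form at an arbitrary level extends to a deep level, and we push the corresponding cycle forward.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: BC} when $K'/K$ is quadratic]
Take $f$, $\varphi$ and $F\neq0$ as in Lemma \ref{lem: nonvanishing}. Choose $S$ and $N$ so that $f$ has level $N$ and $\varphi$ is as in Theorem \ref{thm: theta}. For a cusp form $f'$ on $\Bun_{2,N}(\F_q)$, put
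\[
\vartheta(f')=\sum_{b=(b',b'')}\frac{\theta_\varphi(b)\,f(b')\,f'(b'')}{\#\Aut(b)},
\]
where $b$ runs over the points of $\Bun_N(\F_q)$ with both bundles of degree zero.

First let $f'$ equal $\overline F$ on the bundles whose determinant, with its level structure, is trivial, and let it vanish elsewhere. For $b\in\Bun_N$ we have $\det b'=\Nm\det b''$. Hence $\vartheta(f')$ is a positive multiple of $\int|F|^2$. Extend $f'$ from degree zero to a $\Xi'$-invariant cusp form, and decompose it. We find a cuspidal representation $\pi''$ of $\GL_2(\A')$ and a vector $f''\in\pi''$ with $\vartheta(f'')\ne0$.

Let $\Sigma$ be the finite set of $b$ of degree zero such that both $b'$ and $b''$ lie in the support of a cusp form. Let $Z$ be the degree zero part of the cycle in Theorem \ref{thm: theta}. The degree zero part of $\Sht_N$ is open and closed in the fibre product of $\Sht_{1,N}/\Xi$ and $\Sht_{2,N}/\Xi'$. So cup product with $Z$, followed by the trace map, defines a morphism of sheaves $\cH\otimes\cH'\to\Ql$ on $(U'\times U')_k$. At a point $(x,x)$, Theorem \ref{thm: theta} gives
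\begin{equation}\label{eq: pairing}
\langle\cre(f),\cre(f')\rangle_Z=\vartheta(f')
\end{equation}
for every $\Xi'$-invariant cusp form $f'$.

By (H1)--(H3), the induced morphism of lisse sheaves $\cH(\pi)\otimes\cH'(\pi'')\to\Ql$ is nonzero. Let $\sigma''$ be the Galois representation of $\pi''$. Fixing the second leg, we see that $\sigma'$ and $\sigma''$ admit a nonzero geometrically invariant pairing. Both have rank two, and $\sigma'$ is geometrically irreducible. So $\sigma''$ is the twist of $\sigma'^\vee$ by a character of the Galois group of the constant field. Hence $\pi''$ is the twist of $\pi'^\vee$ by a character which depends only on the degree. In particular $f''$ agrees in degree zero with a vector of $\pi'^\vee$.

Applying \eqref{eq: pairing} to this vector, we conclude that $\cH(\pi)\otimes\cH'(\pi'^\vee)\to\Ql$ is nonzero at $(x,x)$. It is a morphism of lisse sheaves, so it is nonzero at $\eta$. Now apply Lemma \ref{lem: one suffices}.
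\end{proof}

\subsection{Towers of quadratic extensions}
It remains to compose correspondences. This needs an argument because the surfaces are not proper.

\begin{proof}[End of the proof of Theorem \ref{thm: BC}]
By induction we may assume that $K=K_0\subset K_1\subset K_2=K'$ and that the theorem holds for both steps. Let $\pi_i$ and $\sS_i$ be the corresponding representations and surfaces, at levels where the $\pi_i$ have nonzero fixed vectors. Put $\varrho=\sigma'\boxtimes\sigma'^\vee$. It is an irreducible four-dimensional representation of the Galois group of $\eta$.

Let $\sS^\circ\subset\sS_1$ be as in (H4). It is the quotient of a smooth quasi-projective surface of deeper level by a finite group. Choose an equivariant smooth projective compactification $\overline\sS$ of that surface over the perfect closure of the base field. Purely inseparable extensions affect neither cohomology nor cycles with rational coefficients. Let $T$ be the space of invariant classes in $H^2(\overline\sS,\Ql(1))$ which are orthogonal to the boundary curves and to an invariant ample class. By the Hodge index theorem, $T$ is the image of an algebraic orthogonal projector. It is geometrically semisimple by \cite[3.4.1]{Del}.

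The projection $H^2_c(\sS^\circ,\Ql(1))\to T$ is surjective. The constituents of its kernel either have negative weight, coming from $H^1$ of the boundary, or are characters. By (H2) and (H4), the $\varrho$-isotypic part of $T$ is therefore identified with $\bigoplus_\Pi\cH(\Pi)$. Here $\Pi$ runs over the finitely many cuspidal representations over $K_1$ for which $\cH(\Pi)$ is a nonzero sum of copies of $\varrho$. Likewise the $\varrho^\vee$-isotypic part is $\bigoplus_\Pi\cH(\Pi^\vee)$. The cup product pairs these two parts perfectly. By adjointness of Hecke operators, it pairs each $\cH(\Pi)$ with $\cH(\Pi^\vee)$ only.

Take a cycle on $\sS_0\times\sS_1$, pull it back, take its closure in $\sS_0\times\overline\sS$, and compose with the projector. This gives a map $\cH(\pi_0)\to T$, which is determined by the pairings of the original cycle with the $\cH(\Pi^\vee)$. By the theorem for $K_1/K_0$, we can prescribe the pairing for $\Pi=\pi_1$. By strong multiplicity one, a Hecke operator makes the other pairings vanish. Hence every Galois-equivariant map $\cH(\pi_0)\to\cH(\pi_1)\subset T$ is induced by a cycle on $\sS_0\times\overline\sS$. In the same way, the theorem for $K_2/K_1$ shows that every equivariant map $\cH(\pi_2^\vee)\to\cH(\pi_1^\vee)\subset T$ is induced by a cycle on $\overline\sS\times\sS_2$.

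Choose two such maps whose images are not orthogonal. Since $\overline\sS$ is proper, the two cycles can be composed. The result is a cycle on $\sS_0\times\sS_2$ with nonzero pairing on $\cH(\pi_0)\times\cH(\pi_2^\vee)$, and Lemma \ref{lem: one suffices} completes the proof.
\end{proof}

\end{document}
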